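\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\eps{\varepsilon}
\def\x{\mathbf{x}}
\def\X{\mathbf{X}}
\def\DD{\mathcal{D}}
\def\FF{\mathcal{F}}
\def\KK{\mathcal{K}}
\def\WW{\mathcal{W}}
\renewcommand{\S}{\mathbb{S}}
\DeclareMathOperator{\Vol}{Vol}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]

\title[Counting spherical designs]{Counting Spherical Designs:\\ Random Chebyshev-Type Cubatures of Optimal Size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{65D32; 05B30; 60F05.}
\keywords{Chebyshev-type cubature; Spherical design; Local limit theorem; Small ball probability.}

\begin{document}
\begin{abstract}
A spherical design of degree $k$ is a list of $n$ points of $\S^d$ whose uniform distribution has the same moments as the sphere up to degree $k$. This imposes $M\asymp k^d$ conditions. Bondarenko, Radchenko and Viazovska proved that designs exist once $n\ge CM$. We determine how many there are. For $n\ge CM$ and $k$ large, the designs form a set of dimension exactly $dn-M$. As $k$ and $n/M$ tend to infinity, however slowly, its volume is
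\[
|\S^d|^n\left((1+o(1))\frac{k}{e^{1/d}\sqrt{2\pi}}\right)^{M}.
\]
We deduce this from a local limit theorem: the moment vector of $n$ independent uniform points has a continuous density near the origin, whose value there is the Gaussian one up to a factor $e^{o(M)}$. For the sphere, this answers Peled's challenge to analyze random Chebyshev-type cubatures, and does so with a number of nodes of optimal order. We end with some open questions.
\end{abstract}
\maketitle

\section{Introduction}

Let $\sigma$ be the uniform probability measure on the unit sphere $\S^d\subset\R^{d+1}$, $d\ge2$. Points $x_1,\ldots,x_n\in\S^d$, with repetitions allowed, form a \emph{Chebyshev-type cubature} of degree $k$ if
\begin{equation}\label{design}
\frac1n\sum_{i=1}^n f(x_i)=\int f\,d\sigma
\end{equation}
for every polynomial $f$ of degree at most $k$. Following \cite{DGS}, such formulas are also called \emph{spherical designs}. Let $V$ be the space of real polynomials of degree at most $k$ on $\S^d$ with mean zero, and let $M:=\dim V$. Then \eqref{design} is a system of $M\asymp k^d$ equations in $dn$ unknowns.

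Two questions present themselves. For which $n$ does the system have a solution? When it does, how many solutions are there?

The first question has a long history. Seymour and Zaslavsky \cite{SZ} showed that solutions exist for all large $n$. After a series of polynomial bounds, among them those of Korevaar and Meyers \cite{KM} and Kane \cite{Ka}, the correct order was found in \cite{BRV}.

\begin{theorem}[Bondarenko, Radchenko, Viazovska]\label{BRV}
There is $C=C(d)$ such that spherical designs of degree $k$ with $n$ nodes exist for every $n\ge Ck^d$.
\end{theorem}

There are none when $n<ck^d$ \cite{DGS}. Theorem~\ref{BRV} has been extended to Riemannian manifolds \cite{GG}, and Xu and Xu \cite{XX} recently obtained designs with $54k^2$ nodes on $\S^2$. These proofs use the Brouwer degree. They produce a solution but do not measure the set of solutions.

The second question is tied to an approach proposed by Peled \cite[Section 1.2 and Question 4]{P}. One draws the nodes independently from $\sigma$ and asks for the probability that \eqref{design} holds to a very high accuracy. For the cube, Peled proved a local limit theorem when $n$ is sufficiently large, without a bound on $n$. He posed the challenge of finding how small $n$ may be, and named the sphere as the most interesting case. For finite structures, this approach led to the existence and counting theorems of Kuperberg, Lovett and Peled \cite{KLP}, which require $n$ to exceed a large power of the number of equations. For Steiner triple systems, where no such room is available, the count to exponential order is due to Keevash \cite{Ke}. We know of no count of spherical designs in the range of Theorem~\ref{BRV}, nor of a determination of their dimension there.

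This paper has two goals. The first is to carry out the random approach on the sphere with $n$ of the optimal order $k^d$ (Theorem~\ref{LLT}). The second is to find the dimension and the volume of the set of designs (Theorem~\ref{volume}). The next two subsections state the results, and the third describes the method. Section~\ref{proofs} contains the proofs and Section~\ref{open} lists open questions.

\subsection{Random Chebyshev-type cubatures on the sphere}
Give $V$ the inner product of $L^2(\sigma)$. For $\x=(x_1,\ldots,x_n)$, define the \emph{moment vector} $S(\x)\in V$ by
\[
\langle S(\x),f\rangle=\frac1{\sqrt n}\sum_{i=1}^n f(x_i),\qquad f\in V.
\]
Thus $\x$ is a design exactly when $S(\x)=0$. Let $\X=(X_1,\ldots,X_n)$ be independent samples from $\sigma$. The vector $S(\X)$ has mean zero and identity covariance, so the Gaussian prediction for its density at the origin is $(2\pi)^{-M/2}$.

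\begin{theorem}\label{LLT}
For every $d\ge2$ and $\eps>0$ there is $C=C(d,\eps)$ such that the following holds whenever $k\ge C$ and $n\ge Ck^d$. In a neighborhood of the origin, $S(\X)$ has a continuous density $\rho$, and
\[
e^{-\eps M}\le(2\pi)^{M/2}\rho(0)\le e^{\eps M}.
\]
\end{theorem}

In particular, the small ball probability $\P(|S(\X)|\le\eta)$ considered in \cite{P} is asymptotic to a finite positive multiple of $\eta^M$ as $\eta\to0$. By compactness designs exist, so the random approach recovers Theorem~\ref{BRV}. The range of $n$ is therefore optimal up to the value of $C$.

\begin{remark}\label{unbounded}
The theorem has to be local. For $n<ck^{d+1}$, the law of $S(\X)$ has no bounded density on $V$ (Section~\ref{volume_sec}). Hence its characteristic function is not integrable, and the Fourier argument used in \cite{P} cannot reach the range of Theorem~\ref{LLT}.
\end{remark}

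\subsection{The volume of the set of designs}
Let $\DD_{n,k}\subseteq(\S^d)^n$ be the real algebraic set of all designs of degree $k$ with $n$ nodes. Write $\omega_d$ for the area of $\S^d$, and $\Vol$ for the $(dn-M)$-dimensional Hausdorff measure on $(\S^d)^n$. A design is \emph{singular} if the differential of $S$ at it is not onto.

\begin{theorem}\label{volume}
For every $d\ge2$ and $\eps>0$ there is $C=C(d,\eps)$ such that the following holds whenever $k\ge C$ and $n\ge Ck^d$. The set $\DD_{n,k}$ has dimension exactly $dn-M$, the singular designs form a set of smaller dimension, and
\[
e^{-\eps}\frac{k}{e^{1/d}\sqrt{2\pi}}\le\left(\frac{\Vol(\DD_{n,k})}{\omega_d^n}\right)^{1/M}\le e^{\eps}\frac{k}{e^{1/d}\sqrt{2\pi}}.
\]
\end{theorem}

This is the counterpart, for spherical designs, of the count $((1+o(1))v/e^2)^{v^2/6}$ of Steiner triple systems on $v$ points \cite{Ke}. The upper bounds cover all designs, including those whose nodes cluster or lie on a hypersurface of low degree.

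The results have two limitations. The error is $e^{o(M)}$ rather than $1+o(1)$. Also, we do not compute $C$, so we do not improve the constant in Theorem~\ref{BRV}. In particular, the conjecture of Hardin and Sloane \cite{HS}, that $(\frac12+o(1))k^2$ nodes suffice on $\S^2$, is not settled here.

\subsection{The method}
For the upper bound, we use the fact that a design places nearly the right number of nodes in every large cell of a partition. We condition on these numbers. The characteristic function then becomes a product of oscillatory integrals, one for each cell. A single factor may decay very slowly, but Proposition~\ref{key} shows that the product decays at a rate independent of $k$. We derive this from an inequality of Arestov \cite{A}. The division into good and bad points is in the spirit of Donnelly and Fefferman \cite{DF} and Kovrijkine \cite{Ko}. The Brascamp--Lieb inequality then gives the sharp constant. Its use on characteristic functions goes back to Ball \cite{B}; see also \cite{RV}.

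For the lower bound, we move all nodes along a random polynomial vector field and integrate the Jacobian over those fields which produce a design. Changes of variables of this kind are familiar from random matrix theory \cite{J,BLS}. \v Sid\'ak's inequality \cite{Si} lets us keep the field uniformly small without losing a factor $\log k$ in the number of nodes.

\section{Proofs and supplements}\label{proofs}

\subsection{Notation and standard facts}
Constants $C,c>0$ depend only on $d$, unless further parameters are indicated, and may change from line to line. Norms $\|\cdot\|_p$ refer to $\sigma$, and $B(x,r)$ is a geodesic ball. We put $\nu:=n/M$ and
\[
\ell(s):=\log(1+s^2).
\]
Note that $\ell(as)\le a^2\ell(s)$ for $|a|\ge1$, and that the reverse inequality holds for $|a|\le1$.

Let $0<\lambda_1\le\cdots\le\lambda_M$ be the eigenvalues of $-\Delta$ on $V$, with orthonormal eigenfunctions $Y_i$. We have $\lambda_i\asymp i^{2/d}$, and rotation invariance gives
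\begin{equation}\label{trace}
\sum_{i=1}^M\lambda_i^{-1}|\nabla Y_i(x)|^2=M\qquad\text{for all }x\in\S^d.
\end{equation}
Let $D_1,\ldots,D_p$ be the vector fields $x_a\partial_b-x_b\partial_a$ with $a<b$. They are divergence free, they preserve each space of spherical harmonics, and $\sum_\alpha(D_\alpha f)^2=|\nabla f|^2$. We use the following standard facts (see \cite{DX}), in which $P$ is a polynomial of degree at most $4k$.
\begin{enumerate}
\item[(F1)] $\|D_\alpha P\|_q\le4k\|P\|_q$ for $1\le q\le\infty$. Consequently there is a set of $CM$ points on which $\max|P|\ge\frac12\|P\|_\infty$ for every such $P$.
\item[(F2)] If $Z$ is $1/k$-separated and $A\ge1$, then
\[
\sum_{z\in Z}\sup_{B(z,A/k)}|P|\le CA^dk^d\|P\|_1.
\]
\item[(F3)] For $1\le L\le k$ there is an operator $\chi$ which multiplies the harmonics of degree $j$ by a number in $[0,1]$, equal to $1$ for $j\le k$ and to $0$ for $j\ge(1+1/L)k$, and whose norms on $L^1$ and $L^\infty$ are at most $CL^{d+1}$. To see this, take a smooth cutoff, sum by parts $d+1$ times, and use the boundedness of the Ces\`aro means of order $d$.
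\item[(F4)] The sphere can be partitioned into $n$ sets of measure $1/n$ and diameter at most $Cn^{-1/d}$.
\end{enumerate}

\subsection{Polynomials at typical points}
In this section we show that, near most points, a polynomial of degree $k$ resembles a member of a fixed compact family at scale $1/k$. Here ``most'' is measured with a logarithmic weight. We rely on the following result.

\begin{theorem}[Arestov \cite{A}]\label{Arestov}
Suppose that $\Lambda(\sum_{j=0}^m a_jz^j)=\sum_{j=0}^m\gamma_ja_jz^j$ preserves the class of polynomials of degree at most $m$ with no zeros in the open unit disc. Let $\varphi(e^u)$ be a convex non-decreasing function of $u$. Then every polynomial $P$ of degree at most $m$ satisfies
\[
\int_0^{2\pi}\varphi(|\Lambda P(e^{is})|)\,ds\le\int_0^{2\pi}\varphi\big(\max(|\gamma_0|,|\gamma_m|)\,|P(e^{is})|\big)\,ds.
\]
\end{theorem}

\begin{lemma}\label{one_dim}
Let $T$ be a real trigonometric polynomial of degree at most $k$, and write $T^{[j]}:=k^{-j}T^{(j)}$. Call $s$ \emph{tame} if $|T^{[j]}(s)|\le(700\sqrt j)^j|T(s)|$ for all $j\ge1$. Then, with integrals over a period,
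\begin{enumerate}
\item $\int_{\{s\text{ tame}\}}\ell(T)\ge\frac34\int\ell(T)$;
\item $\int\sup_{|u|\le A/k}\ell(T(s+u))\,ds\le C(A)\int\ell(T)$ for every $A>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $T(s)=z^{-k}P(z)$ with $z=e^{is}$ and $\deg P\le2k$. For $0<\lambda\le1$,
\[
iz^kT^{[1]}=P-zP'/k,\qquad z^k(T+i\lambda T^{[1]})=(1+\lambda)P-\lambda zP'/k.
\]
Any polynomial $Q$ of degree at most $2k$ with no zeros in the open disc satisfies $\operatorname{Re}(zQ'/Q)<k$ there. Theorem~\ref{Arestov} therefore applies to both operators, and gives
\begin{equation}\label{Ar}
\int\varphi(|T^{[1]}|)\le\int\varphi(|T|),\qquad
\int\varphi(|T+i\lambda T^{[1]}|)\le\int\varphi((1+\lambda)|T|).
\end{equation}
We use the first inequality with $\varphi=\ell$. In the second we take $\varphi(s):=\int_0^s\ell(r)\,dr/r$, which satisfies
\[
\varphi((1+\lambda)s)-\varphi(s)\le4\lambda\,\ell(s),\qquad
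\varphi(e^ms)-\varphi(s)\ge m\,\ell(s)\quad(m\ge0).
\]
Put $T_j:=\lambda^jT^{[j]}$. Since $T_j$ and $T_{j+1}$ are real, both are at most $|T_j+iT_{j+1}|$ in absolute value. So \eqref{Ar} yields
\[
\int\big(\varphi(|T_{j+1}|)-\varphi(|T_j|)\big)_+\le4\lambda\int\ell(T_j)\le4\lambda\int\ell(T).
\]
Summing over $0\le j<m$, we get
\[
\int\Big(\max_{j\le m}\varphi(|T_j|)-\varphi(|T|)\Big)\le4m\lambda\int\ell(T).
\]
On the set $E_m:=\{\max_{j\le m}|T_j|>e^m|T|\}$ the integrand is at least $m\,\ell(T)$. Hence $\int_{E_m}\ell(T)\le4\lambda\int\ell(T)$.

Apply this for $m=1,2,4,\ldots$ with $\lambda=1/(60\sqrt m)$. The numbers $4\lambda$ sum to less than $1/4$. Suppose $s$ lies in none of the sets $E_m$. Given $j$, choose $m\in[j,2j)$. Then $|T^{[j]}(s)|\le e^{2j}(60\sqrt{2j})^j|T(s)|$, so $s$ is tame. This proves (1).

For (2), note that $\ell(a|P|)$ is subharmonic for every $a>0$, so its circular means increase with the radius. It follows that
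\[
\int\ell(|T(s+iy)|)\,ds\le\int\ell(e^{k|y|}T)\le e^{2k|y|}\int\ell(T).
\]
Now bound $\ell(T(s+u))$ by the mean of the subharmonic function $\ell(|T|)$ over the disc of radius $1/k$ about $s+u$, and integrate in $s$.
\end{proof}

Given $C_0$, let $\FF$ be the family of entire functions $h=\sum_{j\ge1}h_j$ on $\R^d$, with $h_j$ real and homogeneous of degree $j$, such that
\[
|\nabla h(0)|=1,\qquad\sup_{|v|=1}|h_j(v)|\le(C_0/\sqrt j)^j.
\]
This family is compact for the convergence of all derivatives on bounded sets. None of its members is constant.

\begin{lemma}\label{good}
There is $C_0=C_0(d)$ with the following property. For $f\in V$ and $g:=|\nabla f|/k$, there is a set $G\subseteq\S^d$ such that
\begin{equation}\label{mass}
\int_G\ell(g)\,d\sigma\ge\frac1{2d}\int\ell(g)\,d\sigma,\qquad
\int_Gg^2\,d\sigma\ge\frac1{2d}\int g^2\,d\sigma,
\end{equation}
and such that for each $x\in G$ there is $h\in\FF$ with
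\[
f(\exp_x(u/k))=f(x)+g(x)h(u)\qquad\text{for all tangent vectors }u.
\]
\end{lemma}

\begin{proof}
For a unit tangent vector $v$ at $x$, put $T_{x,v}(s):=k^{-1}\frac d{ds}f(\exp_x(sv))$. This is a trigonometric polynomial of degree at most $k$. Let $r(x)$ be the proportion of directions $v$ for which $0$ is tame for $T_{x,v}$.

We have $|T_{x,v}(0)|\le g(x)$, and the mean of $\ell(T_{x,v}(0))$ over $v$ is at least $\ell(g(x))/d$. The geodesic flow preserves the uniform measure on the pairs $(x,v)$. Averaging Lemma~\ref{one_dim}(1) over all great circles therefore gives
\[
\int r\,\ell(g)\,d\sigma\ge\frac3{4d}\int\ell(g)\,d\sigma.
\]
So $G:=\{r\ge1/(4d),\ g>0\}$ satisfies the first inequality in \eqref{mass}. The set $G$ is unchanged when $f$ is replaced by $\delta f$, and letting $\delta\to0$ gives the second inequality.

Let $x\in G$ and define $h$ by the displayed formula. Then
\[
h_{j+1}(v)=\frac{T_{x,v}^{[j]}(0)}{(j+1)!\,g(x)},
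\]
so $|h_j(v)|\le(C/\sqrt j)^j$ for all $j$, on a set of directions of measure at least $1/(4d)$. The Remez inequality of Brudnyi and Ganzburg \cite{BG} states that a polynomial of degree $j$ which is bounded by $1$ on a fixed proportion of a ball is bounded by $C^j$ on the whole ball. Applying it to the cone over these directions shows that $h\in\FF$.
\end{proof}

\subsection{The upper bound}
Fix $0<\eps<1/4$ and $L\ge1$, and assume $k\ge CL$. The \emph{cells} $R$ in this section are the Voronoi cells of a maximal $L/k$-separated set. Each is geodesically convex, contains a ball of radius $L/(2k)$, and lies in the concentric ball of radius $L/k$. There are at most $CM/L^d$ cells.

\begin{lemma}\label{counts}
If $L\ge C(\eps)$, there is a neighborhood $U$ of $0$ in $V$ such that, whenever $S(\x)\in U$, every cell $R$ contains at least $(1-\eps)n\sigma(R)$ nodes.
\end{lemma}

\begin{proof}
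Let $\kappa(x,y)\ge0$ be a Jackson kernel of degree at most $k$ and mean $1$. In terms of the distance $\theta$ from $x$ to $y$, it satisfies $\kappa\le Ck^d(1+k\theta)^{-d-2}$ everywhere, and $\kappa\ge ck^d$ for $\theta\le c/k$.

Let $\mu$ be the uniform measure on the nodes. If $U$ is small, then $|\int\kappa(x,y)\,d\mu(x)-1|\le\eps/3$ for all $y$. Hence every ball of radius $1/k$ has $\mu$-measure at most $Ck^{-d}$. It follows that the nodes at distance more than $\sqrt L/k$ from $y$ contribute at most $C/L$ to the integral.

Let $R'$ be the set of points of $R$ at distance more than $\sqrt L/k$ from its boundary. For $y\in R'$ we obtain $\int_R\kappa(x,y)\,d\mu(x)\ge1-\eps/3-C/L$. Integrating over $y\in R'$ gives $\mu(R)\ge(1-\eps/3-C/L)\sigma(R')$. By convexity, $\sigma(R')\ge(1-C/\sqrt L)\sigma(R)$.
\end{proof}

For $f\in V$, put
\[
\phi_R(f):=\frac1{\sigma(R)}\int_Re^{if}\,d\sigma.
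\]
Let $\tau$ be the law of a random pair $(x,y)$, obtained by choosing a cell $R$ with probability $\sigma(R)$ and then two independent uniform points in it. Define the quadratic form
\[
q(f):=\frac12\int(f(x)-f(y))^2\,d\tau=\|f\|_2^2-\|\Pi f\|_2^2,
\]
where $\Pi$ averages over each cell. The next proposition is the main step. Its constants do not depend on $k$.

\begin{proposition}\label{key}
For every $f\in V$,
\begin{align}
\sum_R\sigma(R)\log\frac1{|\phi_R(f)|}&\ge c(L)\int\ell(f(x)-f(y))\,d\tau,\label{decay}\\
q(f)&\ge cL^{-d}k^{-2}\|\nabla f\|_2^2.\label{qlower}
\end{align}
\end{proposition}

\begin{proof}
Let $g$ and $G$ be as in Lemma~\ref{good}, and let $x\in G\cap R$. Use the gnomonic chart at $x$, magnified by $k$. In this chart, $R$ becomes a convex set which contains $0$, lies in the ball of radius $3L$ about $0$, and contains a ball of radius $L/2$. The measure $\sigma$ becomes $k^{-d}$ times a smooth density. This density is bounded above and below, and its derivatives are bounded.

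The function $f$ becomes $f(x)+g(x)\tilde h$, where $\tilde h$ is a member of $\FF$ composed with the map $u\mapsto k\arctan(|u|/k)\,u/|u|$. These maps converge to the identity as $k\to\infty$. Hence $\tilde h$ belongs to a family of non-constant analytic functions which is compact in $C^\infty$ of the closed ball of radius $3L$, and which does not depend on $k$.

We claim that
\begin{equation}\label{local}
\log\frac1{|\phi_R(f)|}\ge c(L)\,\ell(g(x)).
\end{equation}
At each point of the ball, some directional derivative of $\tilde h$ of positive order is non-zero. By compactness, we may use partitions of unity from a finite list, such that on each piece one such derivative is bounded away from zero. A line meets a convex set in a segment. On each segment we apply van der Corput's lemma \cite[Ch.~VIII, \S1.2]{St}, or integrate by parts if the order is one. This gives $|\phi_R(f)|\le C(L)g(x)^{-c(L)}$, which proves \eqref{local} when $g(x)\ge C(L)$.

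For $g(x)\le C(L)$, let $B$ be the inner ball of radius $L/2$. Then
\[
1-|\phi_R(f)|^2\ge c(L)\iint_{B\times B}\big(1-\cos\big(g(x)(\tilde h(u)-\tilde h(u'))\big)\big)\,du\,du'.
\]
Divided by $g(x)^2$, the integral extends to a continuous function of $(g(x),\tilde h,B)$ on a compact set. This function is positive because $\tilde h$ is not constant on $B$. This completes the proof of \eqref{local}.

Average \eqref{local} over $x\in G\cap R$, sum over the cells and use \eqref{mass}. We find that the left side of \eqref{decay} is at least $c(L)\int\ell(g)\,d\sigma$.

Under $\tau$, the point $x$ is uniform. Given $x$, the point $y$ has density at most $Ck^d$ and lies within distance $2L/k$ of $x$. If $y$ is in direction $v$ from $x$, then
\[
|f(x)-f(y)|\le2L\sup_{0\le s\le2L/k}|T_{x,v}(s)|.
\]
Averaging Lemma~\ref{one_dim}(2) over great circles gives
\[
\int\ell(f(x)-f(y))\,d\tau\le C(L)\int\ell(g)\,d\sigma.
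\]
This proves \eqref{decay}.

For \eqref{qlower}, shrink $B$ towards $0$ by the factor $1/(4L)$. By convexity, the image of $R$ contains a ball of radius $1/8$ inside the unit ball. By compactness, the variance of $\tilde h$ on such a ball is at least a constant $c$, which does not depend on $L$. Hence $\int_R(f-\Pi f)^2d\sigma\ge ck^{-d}g(x)^2$. Summing over the cells gives $q(f)\ge cL^{-d}\int_Gg^2d\sigma$, and \eqref{mass} finishes the proof.
\end{proof}

We use Ball's form of the Brascamp--Lieb inequality \cite{B}. If $u_i$ are unit vectors in $\R^M$ and $c_i>0$ satisfy $\sum c_iu_i\otimes u_i=I$, then for all integrable $F_i\ge0$,
\begin{equation}\label{BL}
\int_{\R^M}\prod_iF_i(\langle u_i,f\rangle)^{c_i}\,df\le\prod_i\Big(\int_\R F_i\Big)^{c_i}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{LLT}: continuity and the upper bound]
Take $L$ large in terms of $\eps$. Condition on the number $n_R$ of nodes in each cell. By Lemma~\ref{counts}, only counts with $n_R\ge(1-\eps)n\sigma(R)$ for all $R$ contribute to the law of $S(\X)$ in $U$. Given such counts, the characteristic function of $\sqrt n\,S(\X)$ is $\prod_R\phi_R(f)^{n_R}$.

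Split the exponent $1-\eps$ as $(1-2\eps)+\eps$. For the first part use $\log(1/|\phi|)\ge(1-|\phi|^2)/2$, and for the second use \eqref{decay}. This gives
\[
\prod_R|\phi_R(f)|^{n_R}\le\exp\Big(-n\int W(f(x)-f(y))\,d\tau\Big),
\]
where
\[
W(s):=\frac{1-2\eps}2(1-\cos s)+\eps\,c(L)\,\ell(s).
\]
The function $W$ vanishes only at $0$ and grows logarithmically. By Laplace's method,
\begin{equation}\label{Laplace}
\int_\R e^{-\beta W}\le(1+\eps)\sqrt{\frac{4\pi}{(1-2\eps)\beta}}\qquad\text{for }\beta\ge C(L,\eps).
\end{equation}

Regard $V$ as a Euclidean space with squared norm $q$. Write
\[
f(x)-f(y)=\sqrt{2a}\,\langle u,f\rangle_q,
\]
with $a=a(x,y)\ge0$ and a unit vector $u=u(x,y)$. By the definition of $q$, we have $\int a\,u\otimes u\,d\tau=I$, and so $\int a\,d\tau=M$. By \eqref{trace} and \eqref{qlower}, for $(x,y)$ in the support of $\tau$,
\[
(f(x)-f(y))^2\le4L^2k^{-2}M\|\nabla f\|_2^2\le C(L)M\,q(f).
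\]
Thus $n/a\ge\nu/C(L)$. When $\nu$ is large, \eqref{Laplace} shows that the function $F(s):=\exp(-nW(\sqrt{2a}\,s)/a)$ has integral at most
\[
I_0:=(1+\eps)\sqrt{\frac{2\pi}{(1-2\eps)n}}.
\]

If $\tau$ had finite support, \eqref{BL} would now give
\begin{equation}\label{integral}
\int_V\exp\Big(-n\int W(f(x)-f(y))\,d\tau\Big)\,df\le(\det q)^{-1/2}I_0^M.
\end{equation}
Here $df$ and $\det q$ refer to the $L^2(\sigma)$ structure of $V$. To pass to the actual $\tau$, use Tchakaloff's theorem to choose finitely supported probability measures on its support which agree with $\tau$ on polynomials of higher and higher degree. They eventually define the same form $q$, and they converge weakly to $\tau$. Fatou's lemma gives \eqref{integral}.

The eigenvalues of $q$ are at most $1$. Since $\Pi$ has rank at most $CM/L^d$, all but that many of them equal $1$. By \eqref{qlower} and the min-max principle, the $i$'th smallest is at least $cL^{-d}(i/M)^{2/d}$. Hence
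\[
\log\det q\ge-CML^{-d}\log(2L)\ge-\eps M.
\]
So each of the conditional laws has a continuous density. For $S(\X)$ this density is at most
\[
n^{M/2}(2\pi)^{-M}e^{\eps M/2}I_0^M\le(2\pi)^{-M/2}e^{C\eps M}.
\]
Averaging over the finitely many counts and renaming $\eps$ completes the proof.
\end{proof}

\subsection{The lower bound}
Let $v(\eta)$ be the volume of the ball of radius $\eta$ in $V$. Given $0<\eps<1/4$, let $\KK$ be the compact set of configurations $\x$ which satisfy
\[
\frac1n\sum_i|\nabla f(x_i)|^2\ge(1-\eps)\|\nabla f\|_2^2\qquad\text{for all }f\in V.
\]
The lower bound of Theorem~\ref{LLT} follows from the next statement.

\begin{proposition}\label{lower}
If $k\ge C(\eps)$ and $\nu\ge C(\eps)$, then
\[
\liminf_{\eta\to0}\frac{\P(|S(\X)|\le\eta,\ \X\in\KK)}{v(\eta)}\ge(2\pi)^{-M/2}e^{-\eps M}.
\]
\end{proposition}

In this section $L:=\min(\nu^\theta,k)$, where $\theta=\theta(d)>0$ is small, and $A\lesssim B$ means $A\le CL^CB$. The exponents in these estimates do not depend on $\theta$. We may therefore choose $\theta$ so that each of the finitely many quantities below which is $\lesssim\nu^{-1/2}$ is at most $C/L$. We may also assume that $L$ is as large as we wish. Put $r:=\sqrt M/k$, so that $rk/\sqrt n=\nu^{-1/2}$.

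\subsubsection*{Balanced configurations}
If $L=k$, we use a single cell $R=B_R=\S^d$. Otherwise, take the partition of (F4) and group its pieces according to the nearest point of a maximal $L/k$-separated set. In both cases there are at most $CM/L^d$ cells. Each cell $R$ lies in a ball $B_R$ of radius $CL/k$, and $n_R:=n\sigma(R)\le C\nu L^d$ is an integer.

Define a Hilbert seminorm by
\[
\|f\|_R^2:=\sum_{j=1}^d\ \sum_{\alpha_1,\ldots,\alpha_j}\Big(\frac Lk\Big)^{2j}\frac1{\sigma(B_R)}\int_{B_R}(D_{\alpha_1}\cdots D_{\alpha_j}f)^2\,d\sigma.
\]
The Sobolev inequality gives $|f(x)-f(y)|\le C\|f\|_R$ for $x,y\in B_R$. Call $\x$ \emph{balanced} if every cell $R$ contains exactly $n_R$ nodes and
\begin{equation}\label{balanced}
\Big|\sum_{x_i\in R}f(x_i)-n\int_Rf\,d\sigma\Big|\le C\sqrt{n_R}\,\|f\|_R\qquad\text{for all smooth }f.
\end{equation}

With a single cell, the count is automatically right. Otherwise $\nu=L^{1/\theta}$, and Stirling's formula shows that all counts are right with probability at least
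\[
\prod_R(e\sqrt{n_R})^{-1}\ge\exp(-CML^{-d}\log L).
\]
Given the counts, the cells are independent. The functional in \eqref{balanced} is then a sum of $n_R$ independent centered vectors of bounded norm in a Hilbert space. By Chebyshev's inequality, \eqref{balanced} holds in each cell with probability at least $1/2$ if $C$ is large. Hence
\begin{equation}\label{prob}
\P(\X\text{ is balanced})\ge e^{-CM/L}.
\end{equation}

Fix a balanced $\x$ and put $\xi(P):=n^{-1/2}\sum_i(P(x_i)-\int P\,d\sigma)$. Sum \eqref{balanced} over the cells and apply (F1) and (F2). For every polynomial $P$ of degree at most $4k$ we obtain
\begin{equation}\label{E1}
|\xi(P)|\lesssim r\|\nabla P\|_1,\qquad
\frac1n\sum_i\sup_{B(x_i,1/k)}|P|\lesssim\|P\|_1.
\end{equation}
Suppose that each $y_i$ is at distance $\lesssim\nu^{-1/2}/k$ from $x_i$. Apply the first bound to $P$ and the second to the polynomials $D_\alpha P$. This gives
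\begin{equation}\label{E2}
\Big|\frac1n\sum_iP(y_i)-\int P\,d\sigma\Big|\lesssim\nu^{-1/2}\|P\|_1.
\end{equation}
Taking $P=|\nabla f|^2$ shows that $(y_1,\ldots,y_n)\in\KK$.

\subsubsection*{Moving the nodes}
Let $k':=\lceil(1+1/L)k\rceil\le2k$. Let $V'=V\oplus V_1$ be the space of mean zero polynomials of degree at most $k'$, where $V_1\perp V$. Then $\dim V_1\le CM/L$. We view $\xi$ as an element of $V'$ and write $\xi=S(\x)+\xi_1$ with $\xi_1\in V_1$. By \eqref{E1} and (F1), $\|\xi\|_2\lesssim\sqrt M$.

Let $\WW$ be the space of $p$-tuples $w=(w_\alpha)$ of polynomials of degree at most $k'$, so that $\dim\WW\le CM$. Put $Df:=(D_\alpha f)_\alpha$. Its adjoint $D^*w=-\sum_\alpha D_\alpha w_\alpha$ maps $\WW$ onto $V'$. We have the orthogonal decomposition
\[
\WW=DV\oplus DV_1\oplus\ker D^*,
\]
and we write $w_2$ for the component of $w$ in $\ker D^*$.

By \eqref{E1} and the Hahn--Banach theorem, there is a tuple $w^\circ$ of bounded functions such that $\|w^\circ\|_\infty\lesssim r$ and $\xi(f)=\langle w^\circ,Df\rangle$ for $f\in V'$. Let $\chi$ be as in (F3), acting on each component, and put $w^*:=-\chi w^\circ\in\WW$. Since $\chi$ is self-adjoint and commutes with $D$,
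\begin{equation}\label{wstar}
D^*w^*=-\chi\xi=-S(\x)-\chi\xi_1,\qquad\|w^*\|_\infty\le Kr.
\end{equation}
Here $K=CL^C\ge1$ does not depend on $\x$. Set $b:=KL$ and $H:=C_1bLr$, where $C_1=C_1(d)$ is large. Note that $H\lesssim r$.

For $w\in\WW$, let $T_w^s$ be the flow of the vector field $Y_w:=n^{-1/2}\sum_\alpha w_\alpha D_\alpha$. Let $T_w$ be the map which applies $T_w^1$ to every node, and let $J_w$ be its Jacobian on $(\S^d)^n$. If $\|w\|_\infty\le2H$, then the flow moves points by a distance $\lesssim\nu^{-1/2}/k$ up to time $1$. So \eqref{E2} applies along the flow, and $T_w\x\in\KK$.

\begin{lemma}\label{flow}
On the ball $\|w\|_\infty\le2H$ we have
\begin{equation}\label{Jac}
\big|\log J_w(\x)+\langle\xi,D^*w\rangle+\tfrac12\|D^*w\|_2^2\big|\lesssim\nu^{-1/2}M.
\end{equation}
Moreover, there is a smooth map $\Theta:\WW\to\WW$ with $\Theta(0)=0$ such that
\begin{equation}\label{straight}
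S(T_w\x)=S(\x)+P_VD^*\Theta(w),
\end{equation}
and on the same ball $\|\Theta'(w)-I\|_{\infty\to\infty}\lesssim\nu^{-1/2}$. Here $P_V$ is the orthogonal projection onto $V$.
\end{lemma}

\begin{proof}
Put $h:=D^*w$, so that $\operatorname{div}Y_w=-n^{-1/2}h$. Then
\[
\log J_w(\x)=-n^{-1/2}\sum_i\int_0^1h(T_w^sx_i)\,ds.
\]
Expand in $s$. By (F1), $\|Y_w^2h\|_\infty\lesssim(rk)^3/n$, so the second order remainder contributes $\lesssim\nu^{-1/2}M$. The term of order zero is $-\langle\xi,h\rangle$. The term of order one is $-\frac1{2n}\sum_i(w\cdot Dh)(x_i)$. By \eqref{E2}, it differs from $-\frac12\langle w,Dh\rangle=-\frac12\|h\|_2^2$ by $\lesssim\nu^{-1/2}M$. This proves \eqref{Jac}.

Define $\Theta(w)\in\WW$ by requiring that, for every tuple $g$ of integrable functions,
\[
\langle\Theta(w)-w,g\rangle=\frac1n\sum_i\int_0^1(w\cdot\chi g)(T_w^sx_i)\,ds-\langle w,\chi g\rangle.
\]
This is legitimate because $\chi g$ depends only on the projection of $g$ to $\WW$. If $g=Df$ with $f\in V$, then $\chi g=g$. In this case the first term on the right equals $n^{-1/2}\sum_i(f(T_w^1x_i)-f(x_i))$, which gives \eqref{straight}.

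Now differentiate the right side in a direction $\dot w$. Two terms arise. The first is the mean over $s$ of
\[
\frac1n\sum_i(\dot w\cdot\chi g)(T_w^sx_i)-\langle\dot w,\chi g\rangle.
\]
By \eqref{E2} and (F3), it is $\lesssim\nu^{-1/2}\|\dot w\|_\infty\|g\|_1$. The second term comes from the variation of the points $T_w^sx_i$. By Gronwall's inequality, this variation is at most $Cn^{-1/2}\|\dot w\|_\infty$. By the second bound in \eqref{E1}, the term is
\[
\lesssim n^{-1/2}\|\dot w\|_\infty\|\nabla(w\cdot\chi g)\|_1\lesssim\nu^{-1/2}\|\dot w\|_\infty\|g\|_1.
\]
Duality gives the bound on $\Theta'-I$.
\end{proof}

\subsubsection*{Integrating over the vector fields}
\begin{proof}[Proof of Proposition~\ref{lower}]
Let $\pi$ be the Gaussian probability density on $\WW$ proportional to
\[
\exp\Big(-\frac12\|D^*w\|_2^2-\frac{k^2}{2b^2}\|w_2\|_2^2\Big).
\]
It does not depend on $\x$. For each $w$ and each event $A$, a change of variables gives $\P(\X\in A)=\E[J_w(\X)1_A(T_w\X)]$. Integrating this against $\pi$, we find that
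\begin{equation}\label{average}
\P(|S(\X)|\le\eta,\ \X\in\KK)\ge\E\big[1_{\{\X\text{ balanced}\}}I_\eta(\X)\big],
\end{equation}
where
\[
I_\eta(\x):=\int_{\|w\|_\infty\le2H}\pi(w)J_w(\x)1_{\{|S(T_w\x)|\le\eta\}}\,dw.
\]

Fix a balanced $\x$, abbreviate $S=S(\x)$, and put
\[
\Psi(w):=\pi(w)\exp\big(-\langle\xi,D^*w\rangle-\tfrac12\|D^*w\|_2^2\big).
\]
By Lemma~\ref{flow} and the contraction principle, $\Theta$ is injective on the ball of radius $2H$, and its image contains the ball of radius $H$. The eigenvalues of $\Theta'$ are within $C/L$ of $1$, so $|\det\Theta'|\le e^{CM/L}$. Also $\|\Theta(w)-w\|_\infty\lesssim\nu^{-1/2}r$, which implies
\[
|\log\Psi(\Theta(w))-\log\Psi(w)|\lesssim\nu^{-1/2}M.
\]
Using \eqref{Jac} and \eqref{straight}, and changing variables by $\Theta$, we get
\begin{equation}\label{linear}
I_\eta(\x)\ge e^{-CM/L}\int_{\|w\|_\infty\le H}\Psi(w)1_{\{|S+P_VD^*w|\le\eta\}}\,dw.
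\end{equation}

Write $D^*w=y+h_1$ with $y\in V$ and $h_1\in V_1$. In the coordinates $(y,h_1,w_2)$,
\[
\Psi(w)\,dw=(2\pi)^{-M/2}e^{-\|y\|_2^2-\langle S,y\rangle}dy\cdot2^{-\dim V_1/2}e^{-\langle\xi_1,h_1\rangle}\,\pi'(dh_1,dw_2).
\]
Here $\pi'$ is the centered Gaussian measure on $DV_1\oplus\ker D^*$ under which $h_1$ has covariance $I/2$, and $w_2$ is independent of it with covariance $(b/k)^2I$. As $\eta\to0$, the variable $y$ is forced to $-S$. At that point the exponential factor in $y$ equals $1$.

By \eqref{wstar}, the field $w^*$ has $y=-S$ and $h_1=-\chi\xi_1$. Let $Z$ be the symmetric set of those $z\in DV_1\oplus\ker D^*$ with $\|z\|_\infty\le H/2$. The set $w^*+Z$ lies in the interior of the ball of radius $H$. Shift the Gaussian integral to $w^*$ and pair $z$ with $-z$, so that the terms linear in $z$ contribute a factor of at least $1$. We see that, after division by $v(\eta)$, the integral in \eqref{linear} has lower limit at least
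\[
(2\pi)^{-M/2}\,2^{-\dim V_1/2}\exp\Big(\langle\xi_1,\chi\xi_1\rangle-\|\chi\xi_1\|_2^2-\frac{k^2}{2b^2}\|w_2^*\|_2^2\Big)\pi'(Z).
\]
Since $0\le\chi\le1$, the first two terms in the exponent have a non-negative sum. The third is at least $-M/(2L^2)$, by \eqref{wstar}.

It remains to bound $\pi'(Z)$. The eigenvalues of $-\Delta$ on $V_1$ exceed $k^2$, so the covariance of $\pi'$ is at most $(b/k)^2I$. Each value $z_\alpha(x)$ therefore has variance at most $Cb^2r^2$. By (F1), membership in $Z$ follows from $CM$ conditions of the form $|z_\alpha(x)|\le cH$. If $C_1$ is large, each of them fails with probability at most $e^{-L^2}$. \v Sid\'ak's inequality \cite{Si} states that symmetric slabs are positively correlated under a centered Gaussian measure. It gives
\[
\pi'(Z)\ge(1-e^{-L^2})^{CM}\ge e^{-CM/L}.
\]

Altogether, $\liminf_{\eta\to0}I_\eta(\x)/v(\eta)\ge(2\pi)^{-M/2}e^{-CM/L}$ for every balanced $\x$. The proposition follows from \eqref{prob}, \eqref{average} and Fatou's lemma, once $L\ge C/\eps$. This also completes the proof of Theorem~\ref{LLT}.
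\end{proof}

\subsection{Dimension and volume}\label{volume_sec}

\begin{proof}[Proof of Theorem~\ref{volume}]
We start with the singular designs, which form a semialgebraic set. Suppose that its dimension is at least $dn-M$. Then it contains a smooth submanifold $\Sigma$ of codimension $m\le M$, on which $S=0$ and the differential $dS$ has constant rank less than $M$.

If $m<M$, then $|S|=O(\eta)$ on the $\eta$-neighborhood of a compact piece of $\Sigma$, and this neighborhood has measure of order $\eta^m$. If $m=M$, then locally there is a smooth unit normal field in the kernel of $dS$. Moving by $\sqrt\eta$ along this field, and by $\eta$ in the other normal directions, keeps $|S|=O(\eta)$ and sweeps out a measure of order $\eta^{M-1/2}$. Both cases contradict the bound $\P(|S(\X)|\le\eta)=O(\eta^M)$ of Theorem~\ref{LLT}. So the singular designs have dimension less than $dn-M$. The other designs form a manifold of dimension $dn-M$.

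Let $\Gamma_\x:=dS\,dS^*$. This is the operator on $V$ with quadratic form $\frac1n\sum_i|\nabla f(x_i)|^2$. Put $\Lambda:=\prod_{i=1}^M\lambda_i$. By \eqref{trace}, the operator $(-\Delta)^{-1}\Gamma_\x$ has trace $M$, so the inequality of arithmetic and geometric means gives $\det\Gamma_\x\le\Lambda$ for every $\x$. For $\x\in\KK$ we also have $\det\Gamma_\x\ge(1-\eps)^M\Lambda$.

Let $\zeta$ be continuous, with compact support in the open set $\{\det\Gamma_\x>0\}$. The coarea formula gives
\[
\lim_{\eta\to0}\frac{\E[\zeta(\X)1_{\{|S(\X)|\le\eta\}}]}{v(\eta)}=\omega_d^{-n}\int_{\DD_{n,k}}\frac{\zeta}{\sqrt{\det\Gamma}}\,d\Vol.
\]
First let $\zeta$ increase to $1$ on that open set, and use Theorem~\ref{LLT}. Then let $\zeta$ decrease to $1_\KK$, and use Proposition~\ref{lower}. We obtain
\[
(1-\eps)^{M/2}e^{-\eps M}\le\frac{\Vol(\DD_{n,k})}{\omega_d^n\,(2\pi)^{-M/2}\Lambda^{1/2}}\le e^{\eps M}.
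\]
In particular, the volume is positive and the dimension is $dn-M$.

The eigenvalue $j(j+d-1)$ has multiplicity asymptotic to a constant times $j^{d-1}$. Hence, as $k\to\infty$,
\[
\frac1{2M}\log\Lambda=\log k+\int_0^1d\,s^{d-1}\log s\,ds+o(1)=\log k-\frac1d+o(1).
\]
Renaming $\eps$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Remark~\ref{unbounded}]
The non-constant monomials of degree at most $k$ in the first $d$ coordinates are linearly independent modulo constants on $\S^d$. The sum of their degrees is some $E\ge ck^{d+1}$. Fix $n$ and $k$, and let $\delta\to0$. With probability of order $\delta^{dn}$, all nodes lie within distance $\delta$ of the pole $(0,\ldots,0,1)$. On this event, the average over the nodes of such a monomial of degree $j$ is $O(\delta^j)$. So $S(\X)$ lies in a fixed set of volume $O(\delta^E)$. A bounded density therefore requires $dn\ge E$.
\end{proof}

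\section{Open questions}\label{open}
\begin{enumerate}
\item What is the true size of the error in Theorem~\ref{LLT}? A formal Edgeworth expansion suggests that $\log((2\pi)^{M/2}\rho(0))$ is negative and of order $M^2/n$. If so, the Gaussian prediction is correct up to $1+o(1)$ exactly when $n/M^2\to\infty$.
\item Fix $\nu$ and let $k\to\infty$ with $n/M\to\nu$. Does $\frac1M\log((2\pi)^{M/2}\rho(0))$ converge? Do non-singular designs exist for every $\nu>1/d$? For $d=2$, a positive answer to the last question would prove the conjecture of Hardin and Sloane \cite{HS}.
\item Is $\DD_{n,k}$ connected for $n\ge Ck^d$? Can one sample efficiently from its normalized volume measure?
\item Does Theorem~\ref{LLT} have an analogue for the cube, the case considered in \cite{P}? There the corners should determine the least number of nodes.
\item Does $S(\X)$ have a positive density at the origin, with $n=O(\dim V)$, for every invariant space $V$ of mean zero functions on a compact connected homogeneous space? This would imply the conjecture of Kane \cite{Ka}.
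\end{enumerate}

\begin{thebibliography}{99}
\bibitem{A} V.~V. Arestov, On integral inequalities for trigonometric polynomials and their derivatives, \emph{Math. USSR-Izv.} 18 (1982), 1--17.
\bibitem{B} K. Ball, Volumes of sections of cubes and related problems, in \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 1376, Springer, 1989, 251--260.
\bibitem{BLS} F. Bekerman, T. Lebl\'e and S. Serfaty, CLT for fluctuations of $\beta$-ensembles with general potential, \emph{Electron. J. Probab.} 23 (2018).
\bibitem{BRV} A. Bondarenko, D. Radchenko and M. Viazovska, Optimal asymptotic bounds for spherical designs, \emph{Ann. of Math.} 178 (2013), 443--452.
\bibitem{BG} Yu.~A. Brudnyi and M.~I. Ganzburg, On an extremal problem for polynomials in $n$ variables, \emph{Math. USSR-Izv.} 7 (1973), 345--356.
\bibitem{DX} F. Dai and Y. Xu, \emph{Approximation Theory and Harmonic Analysis on Spheres and Balls}, Springer, 2013.
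\bibitem{DGS} P. Delsarte, J.~M. Goethals and J.~J. Seidel, Spherical codes and designs, \emph{Geom. Dedicata} 6 (1977), 363--388.
\bibitem{DF} H. Donnelly and C. Fefferman, Nodal sets of eigenfunctions on Riemannian manifolds, \emph{Invent. Math.} 93 (1988), 161--183.
\bibitem{GG} B. Gariboldi and G. Gigante, Optimal asymptotic bounds for designs on manifolds, \emph{Anal. PDE} 14 (2021), 1701--1724.
\bibitem{HS} R.~H. Hardin and N.~J.~A. Sloane, McLaren's improved snub cube and other new spherical designs in three dimensions, \emph{Discrete Comput. Geom.} 15 (1996), 429--441.
\bibitem{J} K. Johansson, On fluctuations of eigenvalues of random Hermitian matrices, \emph{Duke Math. J.} 91 (1998), 151--204.
\bibitem{Ka} D.~M. Kane, Small designs for path-connected spaces and path-connected homogeneous spaces, \emph{Trans. Amer. Math. Soc.} 367 (2015), 6387--6414.
\bibitem{Ke} P. Keevash, Counting designs, \emph{J. Eur. Math. Soc.} 20 (2018), 903--927.
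\bibitem{KM} J. Korevaar and J.~L.~H. Meyers, Spherical Faraday cage for the case of equal point charges and Chebyshev-type quadrature on the sphere, \emph{Integral Transform. Spec. Funct.} 1 (1993), 105--117.
\bibitem{Ko} O. Kovrijkine, Some results related to the Logvinenko--Sereda theorem, \emph{Proc. Amer. Math. Soc.} 129 (2001), 3037--3047.
\bibitem{KLP} G. Kuperberg, S. Lovett and R. Peled, Probabilistic existence of regular combinatorial structures, \emph{Geom. Funct. Anal.} 27 (2017), 919--972.
\bibitem{P} R. Peled, Simple universal bounds for Chebyshev-type quadratures, \emph{J. Approx. Theory} 162 (2010), 2317--2348.
\bibitem{RV} M. Rudelson and R. Vershynin, Small ball probabilities for linear images of high-dimensional distributions, \emph{Int. Math. Res. Not.} (2015), 9594--9617.
\bibitem{SZ} P.~D. Seymour and T. Zaslavsky, Averaging sets: a generalization of mean values and spherical designs, \emph{Adv. Math.} 52 (1984), 213--240.
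\bibitem{Si} Z. \v Sid\'ak, Rectangular confidence regions for the means of multivariate normal distributions, \emph{J. Amer. Statist. Assoc.} 62 (1967), 626--633.
\bibitem{St} E.~M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.
\bibitem{XX} Z. Xu and Z. Xu, Spherical $t$-designs on $\S^2$ with $54t^2$ points, arXiv:2609.15016.
\end{thebibliography}

\end{document}
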